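# Uniqueness for SDEs with fractional noise up to the scaling threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be a $d$-dimensional fractional Brownian motion with any Hurst index $H\in(0,1)$. We prove that $dX=b(t,X)\,dt+dB$ is well posed in law for every $b\in L^q_tL^p_x$ with $1/q+Hd/p\le 1-H$, apart from the endpoints $p=1$ and $q=\infty$ of the critical line. The threshold is sharp. The same holds for finite measure drifts when $H<1/(d+1)$. The solution is strong and pathwise unique if $d=1$, and in all dimensions under a further condition that holds when $H<1/2$ and $2\le p<\infty$. In particular, skew fractional Brownian motion is strongly well posed for every $H<1/2$. We also prove uniqueness for the associated stochastic continuity equation. The main tool is a closed Volterra inequality for the gradient of the path-dependent backward function.

## 1. Introduction

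We study, for $t\in[0,1]$, the equation
$$X_t=X_0+\int_0^t b(r,X_r)\,dr+B_t \tag{1.1}$$
and the continuity equation
$$\partial_t\mu+\operatorname{div}(b\mu)+\operatorname{div}(\mu\dot B)=0. \tag{1.2}$$
Nilssen [N], building on [BNP], constructed solutions of (1.2) for bounded integrable drifts when $H<1/(4d+2)$.

Let $b\in L^qL^p:=L^q([0,1];L^p(\mathbb R^d;\mathbb R^d))$. Zooming in to time scale $\ell$ multiplies the norm of $b$ by $\ell^\kappa$, where
$$\kappa=1-H-\frac{Hd}{p}-\frac1q .$$
For $H=1/2$, the condition $\kappa>0$ is that of Krylov and Röckner [KR]. A central question in regularization by fractional noise is whether $\kappa>0$ implies uniqueness for every $H$.

### Previous results

*Existence.* Weak solutions exist when $\kappa>0$, and somewhat beyond [BLMy, BG]. They also exist for finite measure drifts when $H<1/(d+1)$ [BLMy]. Gu and Yu [GY] study strong existence and record uniqueness in the full subcritical regime as open.

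*Uniqueness for $H<1/2$.* After [NO, CG, L, GG], the best result for integrable drifts is due to Butkovsky, Lê and Matsuda [BLMa]. They prove strong existence and path-by-path uniqueness if $\kappa>0$, $p\ge 2Hd$, and a further condition holds for small $p$. The two extra conditions come from Girsanov's theorem.

Butkovsky and Mytnik [BM] prove weak uniqueness for $b\in C^\alpha$ with $\alpha>\frac12-\frac1{2H}$. For measures this means $H<1/(2d+1)$. In particular, uniqueness for skew fractional Brownian motion ($d=1$, $b=c\delta_0$), a problem highlighted in [BLMy], was open for $1/3\le H<1/2$.

*Uniqueness for $H>1/2$.* Strong uniqueness holds for $b\in C^\alpha$ with $\alpha>1-\frac1{2H}$ [CG, GG]. For bounded autonomous $b$, Butkovsky, Ling and Lucertini [BLL] prove weak uniqueness, and strong uniqueness if $d=1$, when $H<(1+\sqrt5)/4$. The sign drift is treated for all $H>1/2$ in [SM]. Hess-Childs and Rowan [HR] show that pathwise uniqueness can fail for bounded drifts when $d=2$ and $H>1/2$.

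### Setting

Throughout, one of the following holds.

- **(S)** $b\in L^qL^p$, with $p,q\in[1,\infty]$ and $\kappa>0$.
- **(C)** $b\in L^qL^p$, with $p>1$, $q<\infty$ and $\kappa=0$.
- **(M)** $b$ is a time-independent finite $\mathbb R^d$-valued measure, and $H<1/(d+1)$. In this case we put $p=1$.

Let $b_n$ be standard mollifications of $b$, in space-time under (S) and (C), and in space under (M).

Let $k(t)=c_Ht^{H-1/2}$ be the Mandelbrot–van Ness kernel. For an $(\mathcal F_t)$-Brownian motion $W$, define the continuous process
$$V^s_r=\int_s^{r\vee s}k(r-u)\,dW_u .$$
It is independent of $\mathcal F_s$, while $V^t-V^s$ is $\mathcal F_s$-measurable for $t\le s$.

A *weak solution* consists of such a $W$, a fractional Brownian motion $B=\zeta+V^0$ with $\mathcal F_0$-measurable $\zeta$, and a continuous adapted process $X=X_0+\psi+B$ with $X_0$ independent of $B$. The drift $\psi$ must satisfy the following.

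- Under (S) or (C), almost surely $\int_0^1|b(r,X_r)|dr<\infty$ and $\psi_t=\int_0^tb(r,X_r)dr$.
- Under (M), $\psi$ has finite variation, and $\int_0^tb_n(X_r)dr\to\psi_t$ in probability for each $t$.

The second definition includes the class BV of [BLMy]. For $b=c\delta_0$, finite variation is automatic.

Call a pair $(X,B)$ *non-anticipating* if, for each $t$, the conditional law of $X|_{[0,t]}$ given $B$ depends only on $B|_{[0,t]}$. The weak solutions of [NO, BLMy, HR] have this property. Every non-anticipating solution becomes a weak solution in our sense on an enlarged space. Indeed, sample a two-sided Brownian motion $W$ representing $B$, conditionally independently of $X$ given $B$. The increments of $W$ after $t$ are then independent of $(X|_{[0,t]},W|_{(-\infty,t]})$.

### New results

**Theorem 1.** *Let $H\in(0,1)$ and $d\ge1$, and assume (S), (C) or (M). For every initial law, (1.1) has a weak solution, and the law of $(X,B)$ is unique. It is the limit of the corresponding laws for the drifts $b_n$, and it is non-anticipating.*

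**Theorem 2.** *In the setting of Theorem 1, strong existence and pathwise uniqueness hold in each of the following cases:*

*(i) $d=1$;*

*(ii) $H+Hd\,(\frac1p-\frac12)_+<\frac12$, with $p<\infty$ in case (C).*

Part (i) gives strong well-posedness of skew fractional Brownian motion for all $H<1/2$ and $c\in\mathbb R$. This fails at $H=1/2$ for $|c|>1$ [HS]. It also extends Zvonkin's one-dimensional theorem on bounded drifts to every $H\in(0,1)$. Part (ii) removes the condition $p\ge2Hd$ and reaches the critical line. It also replaces the remaining condition of [BLMa] by the weaker one that those authors ask about.

By a *solution of* (1.2) we mean a weakly continuous process $(\mu_t)$ of probability measures, adapted to the completed filtration of $B$, with two almost sure properties. First, $\int_0^1\!\int|b|\,d\mu_t\,dt<\infty$. Second, $\nu_t=\mu_t(\cdot+B_t)$ satisfies
$$\partial_t\nu+\operatorname{div}\big(b(t,\cdot+B_t)\,\nu\big)=0$$
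in distributions.

**Theorem 3.** *Assume (S) or (C). For every probability measure $\mu_0$, equation (1.2) has exactly one solution. It is $\mu_t=\operatorname{Law}(X_t\mid B)$, where $X$ solves (1.1) with initial law $\mu_0$.*

Theorem 3 applies even to the bounded drifts of [HR], whose characteristics are not pathwise unique.

**Sharpness.** If $\kappa<0$, weak uniqueness fails, by a variant of an example in [GG]. Choose $\alpha\in(0,H)$ with $\alpha+\alpha d/p+1/q>1$. Choose $\Psi\in C_c^\infty(\mathbb R^d;\mathbb R^d)$ equal to $\pm e_1$ near $\pm e_1$. Then
$$b(t,x)=\alpha t^{\alpha-1}\Psi(t^{-\alpha}x)$$
lies in $L^qL^p$. Since $t^{-\alpha}B_t\to0$ as $t\to0$, both processes $\pm t^\alpha e_1+B_t$ solve (1.1) up to a positive stopping time. They extend to $[0,1]$ because $b$ is Lipschitz away from $t=0$. Their laws differ.

We do not treat the critical endpoints $p=1$ and $q=\infty$, or path-by-path uniqueness.

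### Method

As in [VZ], we regard conditional expectations as functions of the predicted future path. Uniqueness follows from a bound on their derivative in the direction of a step function. A step is not a Cameron–Martin direction, so we decompose it into smooth bumps.

If the drift is switched off on the support of a bump, the bump has no effect on the later path. Comparing with this modified equation, a device related to [FP], bounds the derivative in terms of the same derivative at later times. The resulting inequality (3.5) is linear and has the natural scaling. Only deterministic shifts of the noise are used, so the law of $X$ need not be absolutely continuous with respect to that of $X_0+B$.

## 2. A priori estimates

Under (S) we may assume $q<\infty$. Under (M) we fix $q<\infty$ so large that $\kappa>0$. Thus always $1<q<\infty$. Put $a=Hd/p$.

By the maximal theorem there is $f\in L^q(0,1)$ with
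$$\|b(t)\|_p,\ \|b_n(t)\|_p\le f(t)\qquad\text{for all $n$ and a.e. } t.$$
Under (M), $f$ is the constant $|b|(\mathbb R^d)$. Constants $C$ may depend on $H,d,p,q,f$, but never on $n$. We write $E_s=E[\,\cdot\mid\mathcal F_s]$.

Let $G_\tau$ be the Gaussian density of $V^0_\tau$, let $P_\tau g=G_\tau*g$, and let $K_\tau(z)=\tau^{-Hd}(1+\tau^{-H}|z|)^{-d-1}$. For $i\le2$ and $1\le l\le m\le\infty$,
$$
\begin{gathered}
|\nabla^iG_\tau|\le C\tau^{-iH}K_\tau,\qquad \|K_\tau*g\|_m\le C\tau^{-Hd(1/l-1/m)}\|g\|_l,\\
K_\tau(z-z')\le K_\tau(z)(1+\tau^{-H}|z'|)^{d+1},\qquad K_\tau\le C\,K_\tau*G_\tau .
\end{gathered}\tag{2.1}
$$

A *perturbed process* on $[t_0,1]$ is a process $U=\theta+V^{t_0}+\psi$. Here $\theta$ is an $\mathcal F_{t_0}$-measurable bounded Borel path, and $\psi$ is continuous, adapted, of finite variation, and zero on $[0,t_0]$. We write $A_{s,t}$ for the variation of $\psi$ on $[s,t]$, and set
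$$U^u_r=\theta_r+\int_{t_0}^uk(r-v)\,dW_v+\psi_u,\qquad t_0\le u\le r .$$
Since $\partial_uP_{r-u}=-\frac12k(r-u)^2\Delta P_{r-u}$, Itô's formula in $u$ gives, for $g\in C_b^\infty$,
$$g(U_r)=P_{r-s}g(U^s_r)+\int_s^r\nabla P_{r-u}g(U^u_r)\cdot\big(k(r-u)\,dW_u+d\psi_u\big). \tag{2.2}$$

Call $(\tilde p,\tilde q)\in[1,\infty]\times(1,\infty)$ *admissible* if
$$\frac1{\tilde q}+\frac{Hd}{\tilde p}+H\max\Big(\frac1{\tilde p},1-\frac1{\tilde q}\Big)<1 .$$
This is an open condition, and $(p,q)$ satisfies it in all three cases. Estimates like the next one were obtained by stochastic sewing in [BLMy, BG].

**Lemma 2.1.** *Let $(\tilde p,\tilde q)$ be admissible, $\tau=t-s$, and $EA_{s,t}<\infty$. For Borel $g$,*
$$E_s\int_s^t|g(r,U_r)|\,dr\le C\tau^{1-Hd/\tilde p-1/\tilde q}\,\|g\|_{L^{\tilde q}(s,t;L^{\tilde p})}\,\big(1+\tau^{-H}E_sA_{s,t}\big).$$

*Proof.* By conditioning on events of $\mathcal F_s$, it suffices to prove this with $E$ in place of $E_s$.

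First let $\tilde p<\infty$. Put $\vartheta=\max(1/\tilde p,1/\tilde q')$, $l=\vartheta\tilde p\ge1$ and $m=\vartheta\tilde q'\ge1$. Let $\mathfrak m(du)=E\,dA_{s,u}$. By (2.1) and (2.2), $|E\phi(U_r)|\le C\Lambda(r)\|\phi\|_l$ for $\phi\in C_c^\infty$, where
$$\Lambda(r)=(r-s)^{-Hd/l}+\int_s^r(r-u)^{-H-Hd/l}\,\mathfrak m(du).$$
Whenever $\Lambda(r)<\infty$, it follows that $U_r$ has a density with $L^{l'}$ norm at most $C\Lambda(r)$. Jensen's inequality gives
$$E|g(r,U_r)|\le\big(E|g(r,U_r)|^{1/\vartheta}\big)^\vartheta\le C\|g(r)\|_{\tilde p}\,\Lambda(r)^\vartheta .$$
Admissibility says exactly that $m(H+Hd/l)<1$. By Minkowski's inequality,
$$\|\Lambda^\vartheta\|_{L^{\tilde q'}(s,t)}=\|\Lambda\|_{L^m(s,t)}^\vartheta\le C\tau^{1/\tilde q'-Hd/\tilde p}\big(1+\tau^{-H}EA_{s,t}\big)^\vartheta .$$
Hölder's inequality in time proves the claim.

In particular, $(r,U_r)$ spends no time in a given Lebesgue-null set. The case $\tilde p=\infty$ now follows from Hölder's inequality. ∎

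Fix $q_0\in(1,q)$ with $(p,q_0)$ admissible, and put
$$\rho(s,t)=(t-s)^{1-a-1/q_0}\|f\|_{L^{q_0}(s,t)},\qquad f^*(t)=\sup_{0\le s<t}\Big(\frac1{t-s}\int_s^tf^{q_0}\Big)^{1/q_0}.$$
Then $f\le f^*$ a.e., $f^*\in L^q$, and $\rho$ increases with the interval. Moreover,
$$\rho(s,t)\le(t-s)^{H+\kappa}\min\big\{\|f\|_{L^q(s,t)},\ (t-s)^{1/q}f^*(t)\big\}. \tag{2.3}$$

Call $U$ *tame* if $E_sA_{s,t}^m\le C_m\rho(s,t)^m$ for all $s<t$ and $m\in\mathbb N$. For all tame processes below, the constants $C_m$ are uniform.

**Lemma 2.2.** *Let $g_j$ be Borel functions with $\|g_j(r)\|_p\le f(r)$ for a.e. $r$. Suppose that almost surely, for all $s<t$,*
$$A_{s,t}\le\liminf_j\int_s^t|g_j(r,U_r)|\,dr .$$
*Then $U$ is tame.*

*Proof.* Stop $\psi$ when $A_{s,\cdot}$ reaches $N$, and denote the stopped variation by $A'$. Apply Lemma 2.1 to the process with stopped drift. By Fatou's lemma,
$$E_sA'_{s,t}\le C\|f\|_{L^q(s,t)}\big((t-s)^H+E_sA'_{s,t}\big).$$
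If $t-s$ is below a fixed threshold, the prefactor is at most $1/2$. Absorb the last term, let $N\to\infty$, and sum over short intervals. This gives $E_sA_{s,t}\le C(t-s)^H$ for all $s<t$.

Lemma 2.1 with $(p,q_0)$ now yields $E_uA_{u,t}\le C\rho(s,t)$ for $u\in[s,t]$. This extends to stopping times $u$ by approximation from above. Finally, the identity $A_{s,t}^m=m\int_s^tA_{u,t}^{m-1}dA_{s,u}$ and induction give $E_sA_{s,t}^m\le m!\,(C\rho(s,t))^m$. ∎

Every weak solution of (1.1) is therefore tame. Under (S) or (C), take $g_j=b$. Under (M), take a subsequence of $(b_n)$ along which the drift integrals converge a.s. at rational times, and use lower semicontinuity of the variation. Solutions with drift $b_n$, switched on at any deterministic time, are also tame.

The next lemma is needed only for measures.

**Lemma 2.3.** *Assume (M). Let $U$ be tame on $[0,1]$, and let $g\in C_b^\infty$ with $\|g\|_1\le2|b|(\mathbb R^d)$. Let $(s_j)$ be a partition of $[0,t]$ with mesh $\tau$, and let $c_j\in[0,1]$ be $\mathcal F_{s_j}$-measurable. Then*
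$$E\Big|\sum_jc_j\int_{s_j}^{s_{j+1}}\big(g(U_r)-P_{r-s_j}g(U_r^{s_j})\big)dr\Big|\le C(\tau^{H/2}+\tau^\kappa).$$

*Proof.* Put $J_j=\int_{s_j}^{s_{j+1}}g(U_r)dr$. By Lemma 2.1,
$$\sum_jE|J_j|^2\le2\sum_jE\int_{s_j}^{s_{j+1}}|g(U_r)|\;E_r\!\int_r^{s_{j+1}}|g(U_v)|\,dv\,dr\le C\tau^H .$$
So the martingale sum $\sum_j c_j(J_j-E_{s_j}J_j)$ has $L^2$ norm at most $C\tau^{H/2}$. By (2.2),
$$\Big|E_{s_j}J_j-\int_{s_j}^{s_{j+1}}P_{r-s_j}g(U^{s_j}_r)dr\Big|\le C\tau^{1-H-Hd}E_{s_j}A_{s_j,s_{j+1}} .$$
Sum over $j$ and take expectations. ∎

## 3. The gradient estimate

Fix a functional $F(y)=\varphi(y_{t_1},\dots,y_{t_N})$ with $\varphi\in C_b^\infty$. Constants may now depend on $F$.

Fix $n$. For a bounded Borel path $\theta:[0,1]\to\mathbb R^d$, let $\Gamma_t\theta$ be the solution $y$ of
$$y_r=\theta_r+\int_t^{r\vee t}b_n(v,y_v)\,dv,\qquad r\in[0,1].$$
Define
$$u_t(\theta)=EF\big(\Gamma_t(\theta+V^t)\big).$$
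By the linearized equation, the directional derivative $\partial_\eta u_t(\theta)$ is the integral of $\eta$ against a finite vector measure on $[0,1]$. Put
$$\nabla u_t(\theta)\cdot e=\partial_{e\mathbf 1_{(t,1]}}u_t(\theta),\qquad L(t)=1+\sup_\theta|\nabla u_t(\theta)| .$$
For fixed $n$, the function $L$ is bounded. It is lower semicontinuous off the points $t_i$, hence Borel. For $s\ge1$ we set $\mathcal F_s=\mathcal F_1$, $u_s=F$, $L(s)=1$ and $\rho(t,s)=\rho(t,1)$.

**Proposition 3.1.** *We have $\sup_n\|L\|_{L^m(0,1)}<\infty$ for every $m<\infty$. If $\kappa>0$, this also holds for $m=\infty$.*

We use three elementary facts.

**(a) Conditioning.** Let $U=\theta+V^t+\psi$ be a perturbed process with $d\psi_r=b_n(r,U_r)dr$ after a time $s\ge t$. Then $U=\Gamma_s(\theta+V^t+\psi_{\cdot\wedge s})$, so
$$E_sF(U)=u_s(\theta+V^t-V^s+\psi_{\cdot\wedge s}).$$

**(b) Lipschitz bound.** If $\theta-\theta'$ is constant on $(s,1]$, then
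$$|u_s(\theta)-u_s(\theta')|\le CL(s)\|\theta-\theta'\|_\infty .$$
This holds because changing $\theta$ on $[0,s]$ changes $\Gamma_s\theta$ only there, and by the same amount.

**(c) Cameron–Martin shifts.** Let $\eta$ be smooth and vanish on $(-\infty,t]$. The convolution of $k$ with $v^{1/2-H}$ is a multiple of $v$. Hence $\eta_r=\int_t^rk(r-v)w_v\,dv$ for $r\ge t$, where
$$w_v=c\int_t^v(v-z)^{1/2-H}\eta''_z\,dz .$$
For bounded measurable $\Phi$, the Cameron–Martin theorem gives
$$\frac d{d\varepsilon}E\Phi(V^t+\varepsilon\eta)\Big|_{\varepsilon=0}=E[\Phi(V^t)I],\qquad I=\int_t^1w_v\cdot dW_v . \tag{3.1}$$
Differentiating the Cameron–Martin density once and twice also gives
$$|\partial_\eta u_t|\le C\|\eta''\|_\infty,\qquad|\partial^2_\eta u_t|\le C\|\eta''\|_\infty^2 . \tag{3.2}$$

*Proof of Proposition 3.1.* Choose $0\le h\in C_c^\infty((\frac12,1))$ with $\int h(v)\,dv/v=1$. Fix $t<1$, a path $\theta$ and a unit vector $e$. Put $h_\ell(r)=h((r-t)/\ell)$, so that
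$$\int_0^\infty h_\ell\,\frac{d\ell}\ell=\mathbf 1_{(t,\infty)}. \tag{3.3}$$

*Step 1: the weight of one bump.* Apply (c) to $\eta=eh_\ell$. Then $w_{t+v}=0$ for $v\le\ell/2$, and
$$|w_{t+v}|\le C\ell\,v^{-H-3/2}.$$
For $v\le2\ell$ this follows by scaling. For $v>2\ell$, integrate by parts twice.

By (3.3), $I=\int_{\ell/2}^\infty I_\lambda\,d\lambda/\lambda$ in $L^2(\Omega)$, where $I_\lambda=\int_t^1h_\lambda(v)\,w_v\cdot dW_v$. The variable $I_\lambda$ is $\mathcal F_{t+\lambda}$-measurable, and
$$\|I_\lambda\|_{L^2(\Omega)}\le C\ell\lambda^{-1-H}.$$

*Step 2: switching off the drift.* Let $Y=\Gamma_t(\theta+V^t)$ and $\tilde Y=\Gamma_{t+\ell}(\theta+V^t)$. By (3.1),
$$\partial_\eta u_t(\theta)=E[F(Y)I].$$
The bump vanishes after $t+\ell$, so $\Gamma_{t+\ell}(y+\varepsilon\eta)=\Gamma_{t+\ell}y+\varepsilon\eta$ for every path $y$. Applying (3.1) again,
$$|E[F(\tilde Y)I]|=\Big|\frac{d}{d\varepsilon}EF(\tilde Y+\varepsilon\eta)\big|_{\varepsilon=0}\Big|\le C\sum_ih_\ell(t_i).$$

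For $s\ge t+\ell$, fact (a) applies to both $Y$ and $\tilde Y$. The two arguments of $u_s$ differ only by the stopped drifts. By (b) and tameness,
$$\big\|E_s[F(Y)-F(\tilde Y)]\big\|_{L^2(\Omega)}\le CL(s)\rho(t,s).$$
Estimate $E[(F(Y)-F(\tilde Y))I_\lambda]$ by conditioning at $s=t+2\lambda$ and using the Cauchy–Schwarz inequality. Integrating in $\lambda$ gives
$$|\partial_{eh_\ell}u_t(\theta)|\le C\sum_ih_\ell(t_i)+C\ell\int_{t+\ell}^\infty\frac{L(s)\rho(t,s)}{(s-t)^{2+H}}\,ds . \tag{3.4}$$

*Step 3: summing the bumps.* Integrate (3.4) against $d\ell/\ell$ and use (3.3). The range $s\ge1$ contributes at most $C\rho(t,1)(1-t)^{-H}\le C$. Therefore
$$L(t)\le C+C\int_t^1\frac{\rho(t,s)}{(s-t)^{1+H}}\,L(s)\,ds. \tag{3.5}$$

If $\kappa>0$, the kernel is at most $C(s-t)^{\kappa-1}$ by (2.3). The singular Gronwall lemma then bounds $L$.

If $\kappa=0$, the kernel is at most $(s-t)^{1/q-1}f^*(s)$. Let $q'<m<\infty$. By the Hardy–Littlewood–Sobolev and Hölder inequalities, the part of the integral over an interval $J$ has $L^m$ norm at most $C\|f^*\|_{L^q(J)}\|L\|_{L^m(J)}$. Split $[0,1]$, independently of $n$, into finitely many consecutive intervals $J_j$ on which $\|f^*\|_{L^q}$ is small. Then
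$$\|L\|_{L^m(J_j)}\le C+\tfrac12\sum_{i\ge j}\|L\|_{L^m(J_i)} .$$
Backward induction on $j$ completes the proof. ∎

## 4. Proof of Theorem 1

### 4.1 Comparison with the smooth equation

Let $X=\omega+\psi$ be any weak solution, where $\omega=X_0+B$. Let $X^n=\Gamma_0\omega$ be the solution with drift $b_n$. We show that
$$EF(X^n)\to EF(X).$$
This determines the law of $X$ from the initial law. It also determines the law of $(X,B)$, since $\psi$ is the limit in probability of $\int_0^\cdot b_n(r,X_r)dr$.

Put $R^n_t=\psi_t-\int_0^tb_n(r,X_r)dr$. Lemma 2.1 and the moment argument of Lemma 2.2 give
$$\big\|\,\|R^n\|_{1\text{-var};[s,t]}\big\|_{L^m(\Omega)}\le C_m(t-s)^H. \tag{4.1}$$

Interpolate by $Y^t=\Gamma_t(\omega+\psi_{\cdot\wedge t})$, so that $Y^0=X^n$ and $Y^1=X$. Let $\phi_{t,r}$ be the flow of $\dot y=b_n(r,\omega_r+y)$. Then $Y^t_r=X_r$ for $t\ge r$, and $Y^t_r=\omega_r+\phi_{t,r}(\psi_t)$ for $t\le r$. Also
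$$\partial_t\phi_{t,r}(y)=-\nabla\phi_{t,r}(y)\,b_n(t,\omega_t+y).$$
The chain rule for continuous paths of finite variation gives the Alekseev–Gröbner formula
$$F(X)-F(X^n)=\int_0^1\Xi_t\cdot dR^n_t,\qquad \Xi_t=\nabla_yF\big(\Gamma_t(\omega+\psi_{\cdot\wedge t}+y\mathbf 1_{(t,1]})\big)\big|_{y=0}. \tag{4.2}$$
For fixed $n$, $\Xi$ is bounded, and it is continuous off the points $t_i$. The path $\Theta_t=\omega-V^t+\psi_{\cdot\wedge t}$ is $\mathcal F_t$-measurable, so
$$g_t:=E_t\Xi_t=\nabla u_t(\Theta_t),\qquad |g_t|\le L(t).$$

### 4.2 Uniqueness under (S) and (C)

By (4.2) and Fubini's theorem,
$$|EF(X)-EF(X^n)|\le E\int_0^1L(t)\,|b-b_n|(t,X_t)\,dt .$$

If $p<\infty$, Lemma 2.1 with $(p,q_0)$ bounds this by $C\|L\|_{L^m}\|b-b_n\|_{L^qL^p}$, where $1/m=1/q_0-1/q$. This tends to zero by Proposition 3.1.

If $p=\infty$, bound it by $\|L\|_{L^{q'}}\big(E\int_0^1|b-b_n|^q(t,X_t)dt\big)^{1/q}$. This tends to zero by dominated convergence, since $b_n\to b$ a.e. and $(t,X_t)$ spends no time in null sets.

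### 4.3 Uniqueness under (M)

Now $L\le C$. By (4.1) and the definition of a solution, $E|R^n_t|\to0$ for each $t$. The variation of $R^n$ need not tend to zero, so we need some regularity of $g$ in time.

Let $0<\tau\le\delta\le1$. Call $t$ *good* if $(t,t+2\delta]$ contains no $t_i$. We claim that, for good $t$ and $t\le t'\le (t+\tau)\wedge1$,
$$|g_t-E_tg_{t'}|\le C\delta^\kappa+C_\delta\tau^{H/2}. \tag{4.3}$$

Define the smooth step $\chi_s(r)=\int_\delta^\infty h((r-s)/\ell)\,d\ell/\ell$, and fix a unit vector $e$. For $s\in\{t,t'\}$ and $\ell\le\delta$, the right side of (3.4) at time $s$ is at most $C\ell^\kappa$. Hence
$$|\nabla u_s\cdot e-\partial_{e\chi_s}u_s|\le C\delta^\kappa .$$
Put $\eta=\varepsilon e\chi_{t'}$ with $\varepsilon>0$. By (3.2), Taylor's formula and $\|\chi_t''-\chi_{t'}''\|_\infty\le C_\delta\tau$,
$$\Big|g_s\cdot e-\frac{u_s(\Theta_s+\eta)-u_s(\Theta_s)}\varepsilon\Big|\le C\delta^\kappa+C_\delta(\varepsilon+\tau),\qquad s\in\{t,t'\}.$$

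Next, let $\psi'$ be the drift of $\Gamma_t(\Theta_t+\eta+V^t)$. By (a),
$$u_t(\Theta_t+\eta)=E_t\,u_{t'}(\Theta_t+\eta+V^t-V^{t'}+\psi'_{\cdot\wedge t'}).$$
On the other hand, $\Theta_{t'}=\Theta_t+V^t-V^{t'}+\psi_{\cdot\wedge t'}-\psi_{\cdot\wedge t}$. By (b) and tameness,
$$|u_t(\Theta_t+\eta)-E_tu_{t'}(\Theta_{t'}+\eta)|\le C\tau^H .$$
The same bound holds with $\eta=0$. Taking $\varepsilon=\tau^{H/2}$ proves (4.3).

Now let $1/\tau$ be an integer, and write $s'=\tau\lceil s/\tau\rceil$. Take partitions $(s_i)$ that refine the grid of step $\tau$ and have mesh tending to zero. By (4.2) and dominated convergence,
$$EF(X)-EF(X^n)=\lim\sum_iE\big[g_{s_i}\cdot(R^n_{s_i}-R^n_{s_{i-1}})\big].$$
Replace $g_{s_i}$ by $E_{s_i}g_{s_i'}$. At good times the error is controlled by (4.3). The other times lie in $N$ intervals of length $2\delta$, where we use $|g|\le C$ and (4.1). Since the increment of $R^n$ is $\mathcal F_{s_i}$-measurable, we may then drop the conditional expectation and sum within each grid interval. This gives
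$$|EF(X)-EF(X^n)|\le C\sum_{j<1/\tau}E|R^n_{(j+1)\tau}-R^n_{j\tau}|+C\delta^\kappa+C\delta^H+C_\delta\tau^{H/2}.$$
Let $n\to\infty$, then $\tau\to0$, then $\delta\to0$.

### 4.4 Existence

Existence is essentially known [BLMy, BG], but it follows quickly from Section 2. The drifts $\psi^n$ of $X^n$ are tight, by tameness and Kolmogorov's criterion. We claim that
$$\lim_{m\to\infty}\limsup_{n\to\infty}E\Big[1\wedge\Big|\int_0^t(b_n-b_m)(r,X^n_r)\,dr\Big|\Big]=0. \tag{4.4}$$

- Under (S) or (C) with $p<\infty$, this follows from Lemma 2.1.
- If $p=\infty$, restrict to the event that $X^n$ stays in a large ball, and use an admissible pair $(\tilde p,q)$ with $\tilde p<\infty$.
- Under (M), use Lemma 2.3 and the fact that $\int_0^1\|P_r(b_n-b_m)\|_\infty dr\to0$ as $n,m\to\infty$.

Take a limit point in law of $(X_0,\zeta,W,B,\psi^n)$. In the limit, $W$ is a Brownian motion for the filtration generated by $X_0$, $\zeta$ and the pasts of $W$ and $\psi$. Fatou's lemma gives $EA_{0,1}<\infty$. By (4.4), $\int_0^tb_m(r,X_r)dr\to\psi_t$ in probability. Under (S) or (C), Lemma 2.1 shows that $E\int_0^1|b(r,X_r)|dr<\infty$ and identifies this limit as $\int_0^tb(r,X_r)dr$. So the limit is a weak solution. By uniqueness, the whole sequence $(X^n,B)$ converges in law.

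Finally, the law of $B$ is fixed. Thus $E[\Phi(X^n)\Psi(B)]\to E[\Phi(X)\Psi(B)]$ for bounded continuous $\Phi$ and bounded measurable $\Psi$. Take $\Phi$ depending only on $[0,t]$, and $\Psi$ with $E[\Psi(B)\mid B|_{[0,t]}]=0$. The left side vanishes, so $(X,B)$ is non-anticipating. ∎

## 5. Proof of Theorem 2

It suffices to show that two solutions $X,Y$ with the same filtration, $W$, $B$ and initial value coincide. Indeed, following Yamada and Watanabe, take two copies of the solution that are conditionally independent given $(X_0,B)$. The pair is jointly non-anticipating, so after enlarging the space they are two such solutions. If they coincide, $X$ is an adapted function of $(X_0,B)$. By Theorem 1, every solution is then this same function.

Put $Z=X-Y=\psi^X-\psi^Y$. This process is continuous and has finite variation.

### 5.1 Dimension one

We use the classical argument that $U=X\vee Y$ is again a solution. Given this, $U_t$, $X_t$ and $Y_t$ have the same law by Theorem 1. Since $U\ge X$ and $U\ge Y$, they are equal.

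The drift of $U$ is $\psi^Y+Z^+$, so $U$ is tame. Under (S) or (C),
$$Z_t^+=\int_0^t\mathbf 1_{Z_r>0}\big(b(r,X_r)-b(r,Y_r)\big)dr,$$
which shows that $U$ is a solution.

Under (M), take a partition $(s_j)$ of $[0,t]$ with mesh $\tau$, and put $c_j=\mathbf 1_{Z_{s_j}>0}$. Then $U^{s_j}_r$ equals $X^{s_j}_r$ if $c_j=1$, and $Y^{s_j}_r$ otherwise. Apply Lemma 2.3 with $g=b_n$ to $U$, $X$ and $Y$, with weights $1$, $c_j$ and $1-c_j$ respectively. The terms containing $P_{r-s_j}b_n$ cancel, and we obtain
$$\limsup_nE\Big|\int_0^tb_n(U_r)dr-\psi^Y_t-\sum_jc_j(Z_{s_{j+1}}-Z_{s_j})\Big|\le C(\tau^{H/2}+\tau^\kappa).$$

The last sum differs from $Z_t^+$ by at most the variation of $Z$ over those partition intervals that contain a zero of $Z$. As $\tau\to0$, this variation tends to $|dZ|([0,t]\cap\{Z=0\})$, which is zero by the coarea formula. By dominated convergence, $\int_0^tb_n(U_r)dr\to\psi^Y_t+Z_t^+$ in $L^1(\Omega)$. This proves (i).

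### 5.2 A density bound

**Lemma 5.1.** *Let $U$ be tame on $[0,1]$, and let $\epsilon>0$. Whenever $r>0$ and $f^*(r)<\infty$, the variable $U_r$ has a density bounded by*
$$D(r)=C_\epsilon\, r^{-Hd}\big(1+r^{1/q}f^*(r)\big)^\epsilon .$$

*Proof.* Put $\ell_j=2^{-j}r$, $r_j=r-\ell_j$ and $\xi_j=U_r^{r_j}$. The variable $\theta_r+V^0_r+\psi_{r_j}$ has density $\pi_j(y)=EG_{\ell_j}(y-\xi_j)$, and it converges to $U_r$ as $j\to\infty$. Clearly $\|\pi_0\|_\infty\le Cr^{-Hd}$.

With $N_j=V^{r_j}_r-V_r^{r_{j+1}}$ and $\Delta_j=\psi_{r_{j+1}}-\psi_{r_j}$, we have
$$\pi_{j+1}(y)-\pi_j(y)=E\big[G_{\ell_{j+1}}(y-\xi_j-N_j-\Delta_j)-G_{\ell_{j+1}}(y-\xi_j-N_j)\big].$$
By (2.1), the expression in brackets is bounded in absolute value by
$$CK_{\ell_j}(y-\xi_j)\;\ell_j^{-H}|\Delta_j|\;\big(1+\ell_j^{-H}(|N_j|+|\Delta_j|)\big)^{d+1}.$$
Put $\sigma_j=\ell_j^{-H}\rho(r_j,r)\le C$. Condition on $\mathcal F_{r_j}$, and use tameness and the last inequality in (2.1). This gives
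$$|\pi_{j+1}-\pi_j|(y)\le C\sigma_j\,EK_{\ell_j}(y-\xi_j)\le C\sigma_j\,(K_{\ell_j}*\pi_j)(y)\le C\sigma_j\|\pi_j\|_\infty .$$
Hence $\sup_j\|\pi_j\|_\infty\le Cr^{-Hd}\exp(C\sum_j\sigma_j)$.

Let $Q=1+r^{1/q}f^*(r)$. By (2.3), $\sigma_j\to0$ uniformly in $r$, and $\sigma_j\le2^{-j/q}Q$. Splitting the sum at $j=q\log_2Q$ gives $C\sum_j\sigma_j\le C_\epsilon+\epsilon\log Q$. The bound on the densities passes to the limit. ∎

Stopping the drift at a deterministic time $u<r$ preserves tameness. Thus $E[P_{r-u}\Phi(U^u_r)]\le D(r)\|\Phi\|_1$ for $\Phi\ge0$. Apply this to $\Phi=(K_{r-u}*|b_n(r)|)^m$, which satisfies $\Phi\le CP_{r-u}\Phi$ by (2.1) and Jensen's inequality. For $i=1,2$ and $p\le m\le\infty$, we obtain
$$\|\nabla^iP_{r-u}b_n(r,U^u_r)\|_{L^m(\Omega)}\le C(r-u)^{-iH-Hd(1/p-1/m)}D(r)^{1/m}f(r). \tag{5.1}$$
The case $m=\infty$ follows directly from (2.1).

### 5.3 Proof of (ii)

We linearize as in [L, BLMa], with (5.1) taking the place of Girsanov's theorem. Write
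$$Z_t=\int_0^tdM_r\,Z_r+\mathcal E^n_t,\qquad M_t=\int_0^1\!\int_0^t\nabla b_n(r,Y_r+\lambda Z_r)\,dr\,d\lambda .$$
Here $\mathcal E^n$ is the difference of the remainders $R^n$ for $X$ and $Y$. It tends to zero in probability at each time. By (4.1), it is tight in $C[0,1]$ and its variation is bounded in probability. By interpolation, for every $\gamma>1$,
$$\|\mathcal E^n\|_{\gamma\text{-var}}\to0\quad\text{in probability}. \tag{5.2}$$

Put $\beta=Hd(\frac1p-\frac12)_+$. By assumption, $H+\beta<1/2$. Also $H+\beta+1/q<1$, because $\beta\le a$, with strict inequality when $p<\infty$. So we can choose $q_1\le2$ with $q_1<q$ and
$$\delta:=1-H-\beta-1/q_1>0 .$$
Take $\epsilon=q/q_1-1$ in Lemma 5.1, and fix $\gamma\in(1,2)$ with $1/\gamma-1/2<\delta$.

*Step 1: variation of $M$ on a block.* For $J=[S,2S]\subset(0,1]$, define
$$\mathcal V(J)=\sup_{\text{partitions of }J}\ \sum_{[u,v]}\big(|M_v-M_u|\wedge1\big)^\gamma .$$
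We show that $\sup_nE\mathcal V(J)$ is bounded in $S$ and tends to zero as $S\to0$.

For $v\in[1,2]$, set $f_S(v)=S^{1/q}f^*(Sv)$ and $\hat f=f_S(1+f_S)^\epsilon$. Since $\|f_S\|_q=\|f^*\|_{L^q(J)}$, the norm $\|\hat f\|_{q_1}$ is bounded in $S$ and tends to zero as $S\to0$.

For $u<r$ in $J$, the right side of (5.1) is at most
$$C(r-u)^{-iH}\Big(\frac{r-u}S\Big)^{-Hd(1/p-1/m)}S^{H-1}\hat f(r/S). \tag{5.3}$$

Let $\mathcal D_j$ be the partition of $J$ into $2^j$ equal intervals, and let $I=[s,t]\in\mathcal D_j$. Apply (2.2) with $g=\nabla b_n(r,\cdot)$ to the tame process $U=Y+\lambda Z$. Integrate in $r$ and use the stochastic Fubini theorem. This gives $M_t-M_s=M_I^1+M_I^2+M_I^3$, where the three terms are, respectively, the averages over $\lambda$ of
$$\int_s^t\nabla P_{r-s}b_n(r,U^s_r)\,dr,$$
$$\int_s^t\Big(\int_u^t\nabla^2P_{r-u}b_n(r,U_r^u)\,k(r-u)\,dr\Big)dW_u,$$
$$\int_s^t\Big(\int_u^t\nabla^2P_{r-u}b_n(r,U_r^u)\,dr\Big)d\psi^U_u .$$

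For the first two terms, use (5.3) with $m=p\vee2$, for which $Hd(1/p-1/m)=\beta$.

For the third, use (5.3) with $m=p\vee p'$, for which $Hd(1/p-1/m)=2\beta$. Combine it with Hölder's inequality and the bound
$$\|b(u,X_u)\|_{L^p(\Omega)}+\|b(u,Y_u)\|_{L^p(\Omega)}\le 2D(u)^{1/p}f(u)\le CS^{H-1}\hat f(u/S).$$
Under (M) we have $m=\infty$. There we use instead $E|d\psi^U_u|\le CS^{H-1}\hat f(u/S)\,du$, which follows from Lemma 5.1 and Fatou's lemma.

After rescaling $I$ to $[\hat s,\hat t]=I/S$, all powers of $S$ cancel:
$$
\begin{aligned}
\|M^1_I\|_{L^2(\Omega)}&\le C\int_{\hat s}^{\hat t}(r-\hat s)^{-H-\beta}\hat f(r)\,dr,\\
E|M^2_I|^2&\le C\int_{\hat s}^{\hat t}\Big(\int_u^{\hat t}(r-u)^{-H-\beta-1/2}\hat f(r)\,dr\Big)^2du,\\
E|M^3_I|&\le C\int_{\hat s}^{\hat t}\!\int_u^{\hat t}(r-u)^{-2H-2\beta}\hat f(r)\hat f(u)\,dr\,du .
\end{aligned}
$$
Sum over $I\in\mathcal D_j$. For the first line use Hölder's inequality and $q_1\le2$. For the other two use Young's convolution inequality, with the kernels restricted to $(0,2^{-j})$. The result is
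$$\sum_{I\in\mathcal D_j}E\big(|M_I^1+M_I^2|^2+|M_I^3|\big)\le C2^{-2j\delta}\|\hat f\|_{q_1}^2 .$$

Up to endpoints, each subinterval of $J$ is a disjoint union of dyadic intervals, at most two from each level. By Minkowski's and Hölder's inequalities,
$$\mathcal V(J)\le C\Big(\sum_j2^{j(1/\gamma-1/2)}\Big(\sum_{I\in\mathcal D_j}|M_I^1+M_I^2|^2\Big)^{1/2}\Big)^\gamma+C\sum_j\sum_{I\in\mathcal D_j}|M_I^3| .$$
Thus $E\mathcal V(J)\le C(\|\hat f\|_{q_1}^\gamma+\|\hat f\|_{q_1}^2)$, as required.

*Step 2: iteration across blocks.* On any interval $[s,t]$, the estimate for Young integrals gives
$$\|Z\|_{\gamma\text{-var}}\le C_\gamma\|M\|_{\gamma\text{-var}}\big(|Z_s|+\|Z\|_{\gamma\text{-var}}\big)+\|\mathcal E^n\|_{\gamma\text{-var}} .$$
Hence there is $c\in(0,1)$ such that $\|M\|_{\gamma\text{-var};[s,t]}\le c$ implies
$$\sup_{[s,t]}|Z|\le2^{H/4}|Z_s|+2\|\mathcal E^n\|_{\gamma\text{-var}} .$$

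Cut each block $J_i=[2^{-i},2^{1-i}]$, $1\le i\le N$, every time the $\gamma$-variation of $M$ since the previous cut reaches $c$. The total number of pieces is at most $N+c^{-\gamma}\sum_{i\le N}\mathcal V(J_i)$.

By Step 1 and Markov's inequality, this number is at most $2N$ with probability tending to one as $N\to\infty$, uniformly in $n$. On that event,
$$\sup_{[2^{-N},1]}|Z|\le2^{HN/2}\big(|Z_{2^{-N}}|+4N\|\mathcal E^n\|_{\gamma\text{-var}}\big).$$
Tameness gives $E|Z_{2^{-N}}|\le C2^{-HN}$. Let $n\to\infty$ using (5.2), and then let $N\to\infty$. We conclude that $Z=0$. ∎

## 6. Proof of Theorem 3

Put $v(t,y)=b(t,y+B_t)$.

*Existence.* Let $X$ be the solution from Theorem 1. The path $X-B$ is an integral curve of $v$, and $E\int_0^1|b(t,X_t)|dt<\infty$. The chain rule and conditioning on $B$ show that $\mu_t=\operatorname{Law}(X_t\mid B)$ satisfies the equation. It is adapted because $(X,B)$ is non-anticipating.

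*Uniqueness.* Let $\mu$ be any solution. We construct a non-anticipating solution $X$ of (1.1) with $\mu_t=\operatorname{Law}(X_t\mid B)$. Theorem 1 then determines $\mu$.

Fix a realization of $B$. Let $\mathcal S$ be the set of probability measures on $C([0,1];\mathbb R^d)$ that have marginals $\nu_t$ and are concentrated on integral curves of $v$. This set is convex. It is also weakly closed, because $v$ can be approximated in $L^1(\nu_t\,dt)$ by bounded continuous fields.

We use Ambrosio's superposition principle in the form given by its proof [AC, Section 3]. Let $\Pi^j$ be the law of the integral curves of
$$\frac{(v\nu_t)*G_{1/j}}{\nu_t*G_{1/j}},$$
started from $\nu_0*G_{1/j}$. Then $(\Pi^j)$ is tight, and all its limit points lie in $\mathcal S$. By construction, the restriction of $\Pi^j$ to $[0,t]$ is measurable with respect to $B|_{[0,t]}$.

Choose a countable family of bounded continuous functions $\Phi$ that determines measures on path space. By Komlós's theorem and a diagonal argument, there is a deterministic subsequence along which the Cesàro means of $\Pi^j(\Phi)$ converge a.s. for every such $\Phi$. By tightness, the Cesàro means of the measures converge a.s. to some $\Pi$. Since $\mathcal S$ is closed and convex, $\Pi\in\mathcal S$. The restriction of $\Pi$ to $[0,t]$ is still measurable with respect to $B|_{[0,t]}$, up to null sets.

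Given $B$, sample a path $y$ from $\Pi$ and put $X=y+B$. This is the required solution. ∎
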